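\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sH}{\mathsf H}
\newcommand{\sN}{\mathsf N}
\newcommand{\sn}{\mathsf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\Db}{\mathrm D^b}
\newcommand{\ot}{\otimes}
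\newcommand{\bt}{\boxtimes}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\sVec}{\mathrm{sVec}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}

\begin{document}

\title[Ideals of finite symmetric tensor categories]{Jones quotients in characteristic $p$, a periodic complex and the ideals of a finite symmetric tensor category.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The tensor ideals in the derived category of a finite group scheme are known to be classified by its cohomology. We prove the same for every finite symmetric tensor category over an algebraically closed field of characteristic $p$, both for thick and for localising ideals, and show that the support of a tensor product is the intersection of the supports of its factors. This proves the conjecture of Nakano, Vashaw and Yakimov for these categories, which include those of all finite supergroup schemes, and answers the question of Benson and Etingof on the stratification of the higher Verlinde categories. We use a periodic complex to reduce the problem to Frobenius kernels of general linear groups. In a special case, its Euler characteristic is the alternating sum by which Iohara, Lehrer and Zhang compute the dimensions of the simple modules of the Jones quotient of the Temperley-Lieb algebra.
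\end{abstract}
\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$. The finite symmetric tensor categories over $k$ include the representation categories of finite groups, finite group schemes and finite supergroup schemes, as well as the higher Verlinde categories $\Ver_{p^n}$ of \cite{BEO,C}. Their objects can seldom be classified. One asks instead which objects may be built from which by means of cones, summands and tensor products; that is, one asks for the tensor ideals of the derived category. The cohomology ring attaches to each object $X$ a variety $\supp(X)$ (see \S\ref{s:id} below), which is expected to contain the answer.

For finite groups this expectation was confirmed in \cite{BCR} for thick ideals, and in \cite{BIK2} for localising ideals, where infinite sums are allowed. The latter, stronger, statement is known as stratification. For finite group schemes the corresponding results are in \cite{FP,BIKP1}. Beyond group schemes, results have been obtained for unipotent supergroup schemes (see e.g.\ \cite{BIKP2}), in characteristic zero (see \cite{BPW}), and recently for the category $\Ver_8^+$ \cite{AAMM}.

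Our purpose here is to prove stratification for every finite symmetric tensor category $\cC$ over $k$ (Theorem \ref{thm:main}). Thus localising ideals correspond to arbitrary subsets of the homogeneous spectrum of the cohomology ring, thick ideals correspond to unions of closed subsets, and for all objects $X$ and $Y$,
\be\label{eq:tpp}
\supp(X\ot Y)=\supp(X)\cap\supp(Y).
\ee
In particular the Balmer spectrum of the stable category of $\cC$ is the projective spectrum of the cohomology ring, as conjectured by Nakano, Vashaw and Yakimov \cite{NVY}. The formula \eqref{eq:tpp} is the positive characteristic counterpart of the theorem of Bergh, Plavnik and Witherspoon \cite{BPW}. The question whether $\Ver_{p^n}$ is stratified was raised by Benson and Etingof \cite[\S1]{BE}.

Iohara, Lehrer and Zhang \cite{ILZ} study the quotient of the Temperley-Lieb algebra by the Jones-Wenzl idempotent on $\ell-1$ strings. They realise it as an endomorphism algebra in a truncated category of tilting modules, and find the dimensions of its simple modules from an alternating sum whose indices advance by $2\ell$ at every second step. In characteristic $p$, with $\ell=p^n$, the same quotient gives rise to $\Ver_\ell$. In \S\ref{s:ver} we use an isomorphism between a shift of weights by $2\ell$ and a homological shift by $2$, which resembles the period of that sum, to compute what becomes of Frobenius twists of $\SL_2$-modules in $\Ver_\ell$.

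This bears on an arbitrary $\cC$ because of the recent theorem \cite{CF,O} that $\cC$ admits a tensor functor to some $\Ver_\ell$. In \S\ref{s:ext} we show that each object of $\cC$ is the image of the natural module under a monoidal functor from the derived category of a general linear group. In \S\ref{s:sc} we prove that if $\cC$ has no Galois coverings, this functor kills all morphisms which vanish on a suitable Frobenius kernel, so that the known results for that kernel may be transported to $\cC$. Coverings are dealt with in \S\ref{s:norm}. In \S\ref{s:diag} the classification is deduced by applying these results to a single object of $\cC\bt\cC$.

\section{Tensor ideals and cohomology.}\label{s:id}

\subsection{Definitions}
Tensor categories and tensor functors are as in \cite{EGNO}, and are always symmetric. In particular tensor functors are exact and faithful. For a group scheme $G$ we write $\Db(G)$ for the bounded derived category of the category $\Rep G$ of finite dimensional modules.

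Let $\cC$ be a finite tensor category, and define the commutative graded ring
\[
\sH(\cC)=\bigoplus_{i\geq0}\Ext^{2i}_\cC(\one,\one).
\]
Its homogeneous elements will be called {\it classes}. A class $\theta$ {\it annihilates} $X\in\Db(\cC)$ if the morphism $\theta\ot X:=\theta\ot\id_X$ is zero. The Koszul object of a sequence of classes is
\[
K(\theta_1,\dots,\theta_s)=\cone(\theta_1)\ot\dots\ot\cone(\theta_s).
\]
By an {\it ideal} of $\Db(\cC)$ we mean a thick subcategory closed under tensoring with arbitrary objects, and $\la X\ra$ denotes the ideal generated by $X$. A proper ideal $\fP$ is {\it prime} if $X\ot Y\in\fP$ implies that $X\in\fP$ or $Y\in\fP$. We shall use the following results of Balmer.

\begin{enumerate}
\item[(B1)] An ideal which is disjoint from a $\ot$-multiplicative family of objects lies in a prime with the same property. Since $\Db(\cC)$ is rigid, every ideal is an intersection of primes \cite[Lemma 2.2, \S4]{B1}.
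\item[(B2)] If $\fP$ is prime, the classes $\theta$ with $\cone(\theta)\notin\fP$ are the homogeneous elements of a homogeneous prime ideal $\rho(\fP)$ of $\sH(\cC)$ \cite[Thm. 5.3]{B2}.
\item[(B3)] The class $\theta^2$ annihilates $\cone(\theta)$. For any morphism $\xi$, the objects $X$ such that $\xi^{\ot m}\ot X=0$ for some $m$ form an ideal \cite[\S2]{B2}.
\item[(B4)] If an exact monoidal functor between two such categories has a right adjoint $U$, the preimages of primes are precisely the primes which do not contain $U(\one)$ \cite[Thm. 1.7]{B3}.
\end{enumerate}

\begin{definition}
An object $X\in\Db(\cC)$ is {\it of Koszul type} if there are classes $\theta_1,\dots,\theta_s$ which annihilate $X$ and satisfy $K(\theta_1,\dots,\theta_s)\in\la X\ra$.
\end{definition}

Applying (B1) to the Koszul objects of classes which annihilate $X$, we obtain the following criterion.

\begin{lemma}\label{lem:crit}
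The object $X$ is of Koszul type if and only if for each prime $\fP$ containing $X$, some class outside $\rho(\fP)$ annihilates $X$.
\end{lemma}

\subsection{Supports}
Let $\cT=\cT(\cC)$ be the ind-completion of $\Db(\cC)$, the latter being regarded as a $k$-linear stable symmetric monoidal $\infty$-category. Its homotopy category is that of complexes of injective ind-objects of $\cC$, and its compact objects are those of $\Db(\cC)$ (cf. \cite{K}). A {\it localising ideal} of $\cT$ is an ideal closed under arbitrary direct sums.

Suppose that $\sH=\sH(\cC)$ is noetherian, and write $\Spec\sH$ for the space of its homogeneous primes. We recall the following from \cite[\S\S4, 5, 8]{BIK1}. For $\fp\in\Spec\sH$, the objects $X$ such that $\Hom^*(C,X)$ is $\fp$-local and $\fp$-torsion for all compact $C$ form a localising ideal $\cT_\fp$. There is an object $\Gamma_\fp\in\cT_\fp$ such that $\Gamma_\fp\ot-$ is isomorphic to the identity on $\cT_\fp$, and is zero on $\cT_{\fp'}$ for $\fp'\neq\fp$. One defines
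\[
\supp(X)=\{\fp\in\Spec\sH\mid\Gamma_\fp\ot X\neq0\}.
\]
If $X$ is compact and $\Hom^*(X,X)$ is a finite $\sH$-module, this is the usual support variety, i.e. the zero set of the annihilator of $X$. The support of an ideal is the union of the supports of its objects.

We shall prove
\begin{theorem}\label{thm:main}
Let $\cC$ be a finite symmetric tensor category over $k$. Then $\sH=\sH(\cC)$ is noetherian, and the following statements hold.
\begin{enumerate}
\item Support is a bijection from the localising ideals of $\cT(\cC)$ to the subsets of $\Spec\sH$.
\item The formula \eqref{eq:tpp} holds for all $X,Y\in\cT(\cC)$.
\item Support is a bijection from the ideals of $\Db(\cC)$ to the unions of closed subsets of $\Spec\sH$. The map $\rho$ is a homeomorphism from the Balmer spectrum of $\Db(\cC)$ to $\Spec\sH$, and identifies the Balmer spectrum of the stable category of $\cC$ with $\Proj\sH$.
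\end{enumerate}
\end{theorem}

The noetherian property (cf. \cite[Conj. 2.18]{EO}) is needed in order to define supports. We derive it in passing (Corollary \ref{cor:fg}), so that the classification carries no finiteness hypothesis.

\section{The Jones quotient in characteristic $p$.}\label{s:ver}

\subsection{Review of the categories $\Ver_{p^n}$}\label{ss:rev}
Fix $\ell=p^n$, where $n\geq1$. Let $V$ be the natural $\SL_2$-module, and let $L(i)$ and $T(i)$ be the simple and indecomposable tilting modules of highest weight $i$. We write $\St_j=T(p^j-1)$, and $N^{(j)}$ for the $j^{\rm th}$ Frobenius twist of $N$. The symbols $S^j$, $D^j$ and $\Lambda^j$ denote symmetric, divided and exterior powers. Standard facts about good filtrations and tilting modules may be found in \cite[II.4, II.E]{J}. In particular, for a connected reductive group $G$, the category $\Db(G)$ is monoidally equivalent to the bounded homotopy category of tilting modules, and a module with a good filtration has a finite left resolution by tilting modules. Further, the direct sums of the $T(i)$ with $i\geq p^j-1$ are closed under tensoring with tilting modules, and are projective over the $j^{\rm th}$ Frobenius kernel.

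The tilting modules for $\SL_2$ form the additive Karoubi envelope of the Temperley-Lieb category, and $\St_n$ is the image of the Jones-Wenzl idempotent on $\ell-1$ strings. The corresponding quotient is described by the first part of the next statement.

\begin{theorem}\label{thm:beo}
\begin{enumerate}
\item {\rm(\cite[Thm. 1.3, \S4]{BEO}, \cite{C})} There is a finite tensor category $\cV=\Ver_\ell$ and a full symmetric monoidal functor $F$ from tilting modules to $\cV$, whose kernel consists of the morphisms which factor through a sum of modules $T(i)$ with $i\geq\ell-1$. The indecomposable projective objects of $\cV$ are the $FT(i)$ with $p^{n-1}-1\leq i\leq\ell-2$. Every tensor functor out of $\cV$ is fully faithful.
\item {\rm(\cite{CF}, \cite{O})} Every finite symmetric tensor category over $k$ admits a tensor functor to $\Ver_{p^n}$ for some $n$.
\end{enumerate}
\end{theorem}

Applying $F$ to complexes, we obtain an exact symmetric monoidal functor
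\[
\Phi:\Db(\SL_2)\longrightarrow\Db(\cV).
\]

\begin{definition}
An $\SL_2$-module $N$ is {\it good} (at level $n$) if $N\ot\St_{n-1}$ has a good filtration. It is {\it pure} if $N$ and $N^*$ are both good.
\end{definition}

The pure modules form the category $\overline{\mathcal T}_n$ of Newton \cite{N}. We record the elementary properties which we need.

\begin{lemma}\label{lem:good}
\begin{enumerate}
\item Good modules are closed under summands, extensions and tensor products. A module with a finite left resolution by good modules is good.
\item If $N$ is good at level $n-1$, then $N^{(1)}$ is good at level $n$.
\item A module whose weights are less than $\ell$ is pure.
\item If $N$ is good then $H^m\Phi N=0$ for $m>0$, and if $N$ is pure then $\Phi N\in\cV$. Hence $\Phi$ preserves short exact sequences of pure modules, and takes a surjection of pure modules with good kernel to an epimorphism.
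\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the same properties of good filtrations, together with the fact that $\St_{n-1}$ is a summand of $\St_{n-1}^{\ot3}$. For (2), note that $N^{(1)}\ot\St_{n-1}\cong\St_1\ot(N\ot\St_{n-2})^{(1)}$, and that $\St_1\ot(S^aV)^{(1)}\cong S^{pa+p-1}V$. It suffices to prove (3) for simple modules. Since $L(b)$ is tilting for $b<p$, this case follows from (1), (2) and Steinberg's tensor product theorem. Finally, $\Phi N\ot F\St_{n-1}\cong\Phi(N\ot\St_{n-1})$, and tensoring with the non-zero object $F\St_{n-1}$ is exact and faithful. This gives (4).
\end{proof}

\subsection{The periodic complex}
Let $U\subset\SL_2$ be the positive root subgroup, and $U_n$ its $n^{\rm th}$ Frobenius kernel. Let $\cM$ be the category of finite dimensional modules for the product of $U_n$ and the diagonal torus. These are the graded modules for $k[u_1,\dots,u_n]/(u_1^p,\dots,u_n^p)$, where $u_i$ has weight $2p^{i-1}$. Write $N\la a\ra$ for $N$ with its weights raised by $a$. We have
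\[
H^*(U_n,k)=k[x_1,\dots,x_n]\ot\Lambda(y_1,\dots,y_n),
\]
where $x_i\in\Ext^2_\cM(k,k\la2p^i\ra)$ and $y_i\in\Ext^1_\cM(k,k\la2p^{i-1}\ra)$; when $p=2$ the relation $y_i^2=0$ is replaced by $y_i^2=x_i$.

The class $z=x_n:k\to k\la2\ell\ra[2]$ is inflated from $U_n/U_{n-1}$. Inverting it \cite[Thm. 3.6]{B2}, we obtain a tensor triangulated quotient $\cP$ of $\Db(\cM)$, in which
\[
\Hom_\cP(A,B)=\varinjlim_j\Hom_{\Db(\cM)}(A,B\la2j\ell\ra[2j]).
\]
Complexes of $\SL_2$-modules are regarded as objects of $\cP$ by restriction.

We shall twice use the following consequence of the filtration of a bounded complex $C$ by its terms. If $h$ is a cohomological functor, and $h(C^j[i])=0$ for all $j$ and all $i\neq0$, then, naturally in $C$,
\be\label{eq:stupid}
h(C[m])\cong H^m(h(C^\bullet)).
\ee

\begin{proposition}\label{prop:per}
Let $P=T(i)$, where $p^{n-1}-1\leq i\leq\ell-2$, and let $C\in\Db(\SL_2)$. There is an isomorphism, natural in $P$ and $C$,
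\[
\Hom_\cV(FP,H^m\Phi C)\cong\Hom_\cP(P,C[m]).
\]
\end{proposition}
\begin{proof}
We first compute $\Hom_\cP(k,Q[m])$ for $Q=T(j)$ with $j\geq p^{n-1}-1$. If $j\geq\ell-1$, then $Q$ is projective in $\cM$, and so is zero in $\cP$. Suppose that $j\leq\ell-2$. Since $Q$ is injective over $U_{n-1}$, its $U_n$-cohomology is that of $Q'=Q^{U_{n-1}}$ over $k[u]/(u^p)$, where $u=u_n$. The minimal resolution of $k$ over this algebra is periodic, with periodicity class $z$. Hence, writing $w=2p^{n-1}$, the groups $\Hom_\cP(k,Q[m])$ are the cohomology groups of the complex of weight spaces
\be\label{eq:cx}
\cdots\xrightarrow{u}Q'_{w-2\ell}\xrightarrow{u^{p-1}}Q'_0\xrightarrow{u}Q'_w\xrightarrow{u^{p-1}}Q'_{2\ell}\xrightarrow{u}\cdots,
\ee
in which $Q'_0$ has degree $0$. The terms of negative degree vanish, because the weights of $Q$ exceed $-\ell$. What remains is the complex which computes $\Ext^*_\cM(k,Q)$.

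Now $k[U]=k[t]$ and $k[U_n]=k[t]/(t^\ell)$, with $t$ of weight $-2$. As the weights of $Q$ are less than $2\ell$, the Hochschild complexes of $U$ and of $U_n$ with coefficients in $Q$ coincide in weight zero. Thus $\Ext^*_\cM(k,Q)$ is the cohomology of a Borel subgroup with coefficients in $Q$. By Kempf's theorem this is $H^*(\SL_2,Q)$, which is concentrated in degree $0$ since $Q$ is tilting.

If $T$ is any tilting module, $P^*\ot T$ is a sum of modules $Q$ of the two kinds just considered. It follows that $\Hom_\cP(P,T[m])=0$ for $m\neq0$, and that $\Hom_\cP(P,T)$ is the quotient of $\Hom_{\SL_2}(P,T)$ by the kernel of $F$, which is $\Hom_\cV(FP,FT)$. To complete the proof, represent $C$ by a complex of tilting modules and apply \eqref{eq:stupid}.
\end{proof}

\begin{remark}
Take $n=1$ and $Q=T(t)\ot V^{\ot m}$, where $t\leq\ell-2$. The Euler characteristic of \eqref{eq:cx} is then the alternating sum given in \cite[\S4]{ILZ} for the dimension of the simple module $L_t(m)$ of the Jones quotient.
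\end{remark}

\subsection{Frobenius twists}
The module $L=L(p-2)^{(n-1)}$ is pure, and we put $\psi=\Phi L\in\cV$. In $\cM$ there is an exact sequence
\[
0\to k\la\ell\ra\to L(p-1)^{(n-1)}\la p^{n-1}\ra\to L\to0.
\]
Its middle term is inflated from a free module for $U_n/U_{n-1}$, and is therefore annihilated by $z$. Hence $L\cong k\la\ell\ra[1]$ and $L\ot L\cong k$ in $\cP$. By Proposition \ref{prop:per}, $\psi\ot\psi\cong\one$. If $p=2$ then $\psi=\one$. If $p$ is odd then $\psi$ has dimension $-1$, and generates a copy of the category $\sVec$ of super vector spaces. We write $\psi^m$ for $\one$ or $\psi$, according as $m$ is even or odd.

\begin{corollary}\label{cor:tw}
Let $N$ and $N'$ be $\SL_2$-modules on which the $n^{\rm th}$ Frobenius kernel acts trivially.
\begin{enumerate}
\item We have $H^m\Phi N\cong N_{m\ell}\ot\psi^m$, naturally in $N$.
\item Let $c\in\Ext^{2d}_{\SL_2}(N,N')$, and let $\overline c:N\to N'$ be the coefficient of $z^d$ in the image of $c$ in $H^{2d}(U_n,k)\ot\Hom_k(N,N')$. Then the map $H^m\Phi N\to H^{m+2d}\Phi N'$ induced by $c$ is $\overline c\ot\id$.
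\end{enumerate}
\end{corollary}
\begin{proof}
In $\cM$ we have $N=\bigoplus_mN_{m\ell}\ot k\la m\ell\ra$. In $\cP$, a power of $z$ identifies $k\la m\ell\ra$ with $k[-m]$ or $L[-m]$, according to the parity of $m$. So (1) follows from Proposition \ref{prop:per}. A monomial of degree $2d$ other than $z^d$ lies in $\Ext_\cM^{2d}(k,k\la a\ra)$ with $a<2d\ell$. It therefore contributes nothing to the component of $c$ from $N_{m\ell}$ to $N'_{(m+2d)\ell}$, which proves (2).
\end{proof}

\section{Exterior powers and general linear groups.}\label{s:ext}

Symmetric and exterior powers, and other polynomial functors, have been studied in $\cV$ in \cite{CEN,N,CF}. We give direct proofs of what we require.

\subsection{Purity of exterior powers}
Hermite reciprocity holds over any field in the following form \cite[\S3]{AFPRW}:
\be\label{eq:herm}
S^m(D^jV)\cong\Lambda^j(S^{m+j-1}V)\cong D^j(S^mV).
\ee
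We also have, for any module $E$ and $m\geq1$, the exact Koszul complexes
\begin{gather}
0\to\Lambda^mE\to\dots\to\Lambda^2E\ot S^{m-2}E\to E\ot S^{m-1}E\to S^mE\to0,\label{eq:k1}\\
0\to D^mE\to\dots\to D^2E\ot\Lambda^{m-2}E\to E\ot\Lambda^{m-1}E\to\Lambda^mE\to0.\label{eq:k2}
\end{gather}

\begin{lemma}\label{lem:herm}
Let $0\leq a<\ell$. Then $\Lambda^j(S^aV)$ is pure for all $j$, and $S^m(D^aV)\cong D^a(S^mV)$ is good for all $m$.
\end{lemma}
\begin{proof}
For given $a$, the first assertion implies that all $\Lambda^j(D^aV)$ are pure, by duality. The second then follows from \eqref{eq:k1} by induction on $m$.

We prove the first by induction on $a$. If $j\leq1$ or $j\geq a$, Lemma \ref{lem:good}(3) applies. Otherwise both $j$ and $m=a+1-j$ are less than $a$. By \eqref{eq:herm}, $\Lambda^j(S^aV)$ is isomorphic to $S^m(D^jV)$ and its dual to $S^j(D^mV)$, and both are good by induction.
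\end{proof}

\begin{proposition}\label{prop:pure}
If the weights of $M$ are less than $\ell$, then $\Lambda^jM$ is pure for all $j$.
\end{proposition}
\begin{proof}
A composition series of $M$ induces a filtration of $\Lambda^jM$ by tensor products of exterior powers of simple modules. We may therefore take $M=L(b)$ with $b<\ell$. Since $M$ is then self dual, of dimension at most $\ell$, it suffices to show that $\Lambda^jM$ is good for $j<\ell$.

We use induction on $n$, the case $n=1$ being contained in Lemma \ref{lem:herm}. Write $M=A\ot B$, where $A=S^{b_0}V$ with $b_0<p$, and $B=L(b')^{(1)}$ with $b'<p^{n-1}$. By induction and Lemma \ref{lem:good}(2), the exterior powers of $B$ are pure. The Cauchy filtration \cite[III.2]{ABW} of $\Lambda^j(A\ot B)$ has quotients $\Delta_\lambda(A)\ot\nabla_{\lambda'}(B)$, where $\lambda$ is a partition of $j$, $\Delta_\lambda(A)$ is a Weyl module for $\GL(A)$, and $\nabla_{\lambda'}(B)$ is a dual Weyl module for $\GL(B)$.

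The second factor has a finite left resolution by polynomial tilting modules for $\GL(B)$. These are summands of sums of tensor products of exterior powers of $B$ \cite{Do}, so this factor is good. The first factor has a finite projective resolution over the Schur algebra of degree $j$. Its terms are summands of sums of tensor products of modules $D^iA$ with $i\leq j<\ell$, and these are good by Lemma \ref{lem:herm}. Hence the first factor is also good.
\end{proof}

\begin{lemma}\label{lem:epi}
Let $M$ be a quotient of a tilting module $T$ whose weights are at most $\ell-2$. Then $\Phi(M^{\ot j})\to\Phi(\Lambda^jM)$ is an epimorphism for all $j$.
\end{lemma}
\begin{proof}
Let $E=S^aV$ with $a\leq\ell-2$. If $\Lambda^jE\neq0$ then $j<\ell$, so by \eqref{eq:k2} and Lemma \ref{lem:herm} the kernel of $E\ot\Lambda^{j-1}E\to\Lambda^jE$ is good. By Lemma \ref{lem:good}(4) and induction on $j$, the conclusion holds for $E$. It follows that it holds for direct sums of such modules.

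A good filtration of $T$ makes $T^{\ot j}\to\Lambda^jT$ a filtered map, all of whose layers are pure. We have just seen that $\Phi$ takes the associated graded map to an epimorphism, so the conclusion holds for $T$. Finally, if $M=T/M'$, the kernel of $\Lambda^jT\to\Lambda^jM$ is filtered by the modules $\Lambda^iM'\ot\Lambda^{j-i}M$ with $i\geq1$, which are pure by Proposition \ref{prop:pure}. Hence $\Phi(\Lambda^jT)\to\Phi(\Lambda^jM)$ is an epimorphism, and the result follows.
\end{proof}

\subsection{The functor attached to an object}

\begin{theorem}\label{thm:psi}
Let $\omega:\cE\to\cV$ be a tensor functor, and let $Z\in\cE$ be non-zero. There is an $\SL_2$-module $M$ with weights at most $\ell-2$, and an exact symmetric monoidal functor
\[
\Psi:\Db(G)\longrightarrow\Db(\cE),\qquad G=\GL(M),
\]
such that $\Psi M=Z$ and
\be\label{eq:comp}
\omega(H^m\Psi C)\cong H^m\Phi(C|_{\SL_2}),
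\ee
naturally in $C\in\Db(G)$ and compatibly with even shifts.
\end{theorem}
\begin{proof}
Projective and injective objects of $\cV$ coincide. So by Theorem \ref{thm:beo}(1), $\omega Z$ is the image of $Ff$ for some map $f:T\to T'$ of tilting modules with weights at most $\ell-2$. Let $M$ be the image of $f$ (cf. \cite[Thm. 2]{N}). By Lemma \ref{lem:good}, $\Phi M\cong\omega Z$.

The antisymmetriser on $M^{\ot j}$ factors as $M^{\ot j}\to\Lambda^jM\to M^{\ot j}$. By Lemma \ref{lem:epi}, applied to $M$ and to $M^*$, the functor $\Phi$ takes the first map to an epimorphism and the second to a monomorphism. Thus if $A^jZ$ is the image of the antisymmetriser on $Z^{\ot j}$, we have $\omega(A^jZ)=\Phi(\Lambda^jM)$ as quotients of $\omega(Z)^{\ot j}$. For a sequence $\lambda$ of positive integers, let $\Lambda^\lambda M$ and $A^\lambda Z$ be the corresponding tensor products.

We claim that for each $G$-map $g:\Lambda^\lambda M\to\Lambda^\mu M$ there is a morphism $\Psi g:A^\lambda Z\to A^\mu Z$ with $\omega\Psi g=\Phi g$. We may suppose that $\lambda$ and $\mu$ have the same sum $d$, for otherwise $g=0$. Then $g$ is induced by the action on $M^{\ot d}$ of an element $\tau$ of the group algebra $k\mathfrak S_d$. When $\dim M\geq d$, this is because $M^{\ot d}$ is projective over the Schur algebra, with endomorphism algebra $k\mathfrak S_d$. The general case follows because truncation to a smaller general linear group is surjective on homomorphisms between tilting modules \cite[\S4.2, A3]{Do}. The composite $Z^{\ot d}\xrightarrow{\tau}Z^{\ot d}\to A^\mu Z$ factors through $A^\lambda Z$, since it does so after the exact faithful functor $\omega$ is applied. This proves the claim.

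As $\omega$ is faithful, $\Psi$ respects composition, tensor products and the symmetry. It extends to sums of summands, i.e. to all polynomial tilting modules. The category of all tilting modules is obtained from these by inverting the determinant, whose image $A^{\dim M}Z$ is invertible because $\omega$ takes it to $\one$. So $\Psi$ extends to all tilting modules, with $\omega\Psi\cong\Phi$, and thence termwise to $\Db(G)$. By Proposition \ref{prop:pure}, tilting $G$-modules restrict to pure modules, and \eqref{eq:comp} is therefore the case $h=H^0\Phi$ of \eqref{eq:stupid}.
\end{proof}

\section{Simply connected categories.}\label{s:sc}

We say that a finite tensor category is {\it simply connected} if each of its separable commutative algebras is a product of copies of $\one$. Throughout this section $\cE$ is simply connected, $\omega:\cE\to\cV$ is a tensor functor, and $\cE$ contains an object of tensor square $\one$ which $\omega$ takes to $\psi$. This object will also be written $\psi$. We shall prove

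\begin{theorem}\label{thm:sc}
Every object $Z$ of $\cE$ is of Koszul type.
\end{theorem}

We may assume that $Z\neq0$. Take $M$, $G$ and $\Psi$ as in Theorem \ref{thm:psi}, and fix a basis of $M$ in order to define Frobenius twists of $G$-modules. Let $G_r$ be the $r^{\rm th}$ Frobenius kernel of $G$.

\subsection{Constant complexes and free complexes}
\begin{definition}
An object $Y\in\Db(\cE)$ is {\it constant} if $H^mY\cong h^m(Y)\ot\psi^m$ for all $m$, where $h^m(Y)=\Hom(\psi^m,H^mY)$. It is {\it free} if it is a direct sum of objects $\psi^m[-m]$.
\end{definition}

Evidently a constant object $Y$ is free if and only if each element of each $h^m(Y)$ is induced by a morphism $\psi^m[-m]\to Y$.

\begin{lemma}\label{lem:const}
There is an integer $r\geq n$ such that $\Psi N$ is constant for every $G/G_r$-module $N$.
\end{lemma}
\begin{proof}
The objects of $\cE$ which $\omega$ takes to sums of copies of $\one$ form a finite tensor subcategory with a fibre functor to vector spaces. This is $\Rep G'$ for a finite group scheme $G'$. The functions on the component group of $G'$ form a separable algebra with one dimensional invariants, so $G'$ is infinitesimal, say of height $s$.

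For $N\in\Rep G$ put $\Theta(N)=\bigoplus_mH^m\Psi(N^{(n)})\ot\psi^m$. By the K\"unneth formula $\Theta$ is monoidal, and it is symmetric because the symmetry of $\psi$ cancels the Koszul sign. By \eqref{eq:comp} and Corollary \ref{cor:tw}(1), it is exact and takes values in $\Rep G'$. By Tannaka duality, $\Theta$ is isomorphic to restriction along a homomorphism $G'\to G$. Hence $\Theta(N^{(s)})$ is trivial for all $N$, and we may take $r=n+s$.
\end{proof}

We fix such an $r$. By \eqref{eq:comp} and Corollary \ref{cor:tw}, for $G/G_r$-modules $N$ we have
\be\label{eq:h}
h^m(\Psi N)=N_{m\ell},
\ee
the weight being taken with respect to $\SL_2$, and an extension class $c$ of even degree between such modules acts on these spaces as $\overline c$.

The next lemma adapts Deligne's proof \cite{De} that a complex with the hard Lefschetz property is the sum of its cohomology objects.

\begin{lemma}\label{lem:del}
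Let $Y$ be constant, and let $e_i:Y\to Y[2d_i]$ be morphisms. Suppose that no non-zero endomorphism of $h^*(Y)$ of negative degree commutes with all the $h^*(e_i)$. Then $Y$ is free.
\end{lemma}
\begin{proof}
For $X\in\cE$ consider the spectral sequence
\[
E_2^{a,b}=\Ext^a(X,H^bY)\Longrightarrow\Hom(X,Y[a+b]).
\]
Let $s\geq2$, and suppose that the differentials before $d_s$ vanish for all $X$. Then $d_s$ is given by composition with the elements
\[
d_s(\id_{H^bY})\in\Ext^s(\psi^b,\psi^{b+1-s})\ot\Hom_k(h^b(Y),h^{b+1-s}(Y)).
\]
The first factor depends only on the parity of $b$, and its two values are identified by tensoring with $\psi$. So these elements together define an element of $\Ext^s(\one,\psi^{1-s})\ot\End_k(h^*(Y))$, whose second components have degree $1-s<0$. The spectral sequence is natural in $Y$, so this element commutes with every $1\ot h^*(e_i)$, and is therefore zero. Thus the spectral sequence degenerates, and every map $\psi^b\to H^bY$ is induced by a morphism $\psi^b[-b]\to Y$.
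\end{proof}

\subsection{The universal classes}
Friedlander and Suslin \cite{FS} constructed extension classes whose Frobenius twists are elements
\[
e_i\in\Ext_G^{2p^{i-1}}(M^{(r)},M^{(r)}),\qquad1\leq i\leq r.
\]
We require the following result of Suslin, Friedlander and Bendel \cite[\S1 and Thm. 5.2]{SFB}. Any homomorphism $\nu:U_r\to G$ has the form $\nu(t)=\prod_{i=1}^r\exp(t^{p^{i-1}}\alpha_i)$, for commuting matrices $\alpha_i$ with $\alpha_i^p=0$. Moreover, with the $e_i$ suitably normalised,
\be\label{eq:sfb}
\text{the coefficient of $x_r^{p^{i-1}}$ in $\nu^*e_i$ is $\alpha_i^{(r)}$,}
\ee
where $\alpha^{(r)}$ is obtained from $\alpha$ by raising its entries to the power $p^r$.

\begin{proposition}\label{prop:free}
For every $G/G_r$-module $N$, the object $\Psi N$ is free.
\end{proposition}
\begin{proof}
First take $N=M^{(r)}$. Let $\nu$ be the composite of the Frobenius map $U_r\to U_n$, $t\mapsto t^{p^{r-n}}$, with the action of $U_n$ on $M$. The former map pulls back $x_j$ and $y_j$ to $x_{j+r-n}$ and $y_{j+r-n}$. So by \eqref{eq:sfb}, $\Psi e_i$ acts on $h^*(\Psi N)=M^{(r)}$ as $\overline e_i=\alpha_i^{(r)}$.

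An endomorphism of $M^{(r)}$ of negative degree has the form $\beta^{(r)}$, where $\beta\in\End_k(M)$ has negative weight. If it commutes with the $\alpha_i^{(r)}$, then $\beta$ commutes with the $\alpha_i$, and hence with $U_n$. But the weights of $M$ lie between $2-\ell$ and $\ell-2$, so the divided powers of order at least $\ell$ of the root vector act on $M$ as zero. Therefore $\beta$ commutes with $U$. A non-zero $U$-invariant weight vector in the $\SL_2$-module $\End_k(M)$ has non-negative weight, whence $\beta=0$. By Lemma \ref{lem:del}, $\Psi(M^{(r)})$ is free.

The $G/G_r$-modules $N$ for which $\Psi N$ is free are closed under sums, tensor products and duals. They are closed under quotients, by \eqref{eq:h} and the criterion which follows the definition of freeness, and hence under submodules. Since $M^{(r)}$ is a faithful $G/G_r$-module, they comprise all $G/G_r$-modules.
\end{proof}

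Since $G/G_r$ is affine, Shapiro's lemma shows that for $A,B\in\Db(G)$,
\be\label{eq:shap}
\Hom_{\Db(G_r)}(A,B)\cong\varinjlim_N\Hom_{\Db(G)}(A,B\ot N),
\ee
where $N$ runs over the finite dimensional submodules of $k[G/G_r]$ which contain the constants. The map from right to left is restriction, followed by evaluation at $1\in G$.

\begin{corollary}\label{cor:kill}
If a morphism $g$ of $\Db(G)$ restricts to zero on $G_r$, then $\Psi g=0$.
\end{corollary}
\begin{proof}
By \eqref{eq:shap}, $g\ot\iota=0$ for one of the inclusions $\iota:k\to N$. The morphism $\Psi\iota:\one\to\Psi N$ is non-zero on $H^0$ by \eqref{eq:h}, and its target is free. It is therefore a split monomorphism, and $\Psi g\ot\Psi\iota=0$ implies that $\Psi g=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sc}}
Let $I$ be the annihilator of $M$ in the even cohomology ring of $G_r$. It is stable under conjugation by $G(k)$, and by \cite{FS} is generated by finitely many classes $f_1,\dots,f_s$. For a finite group scheme, an object lies in the ideal generated by a non-zero module whenever its support variety is contained in that of the module. This is proved for the stable category in \cite{FP,BIKP1}, and it follows for the derived category because every non-zero ideal contains the projective modules. Hence in $\Db(G_r)$,
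\be\label{eq:fp}
K(f_1^a,\dots,f_s^a)\in\la M\ra\quad\text{for all }a\geq1.
\ee

Let $d_j$ be the degree of $f_j$. By \eqref{eq:shap}, $f_j$ arises from a morphism $c_j:N_j^*[-d_j]\to k$ of $\Db(G)$, where $N_j\subset k[G/G_r]$. The restriction of $c_j$ to $G_r$ is a $G(k)$-equivariant linear map $N_j^*\to H^{d_j}(G_r,k)$, which takes evaluation at $1$ to $f_j$. The translates of this functional span $N_j^*$, so the image of the map lies in $I$. Let $c:C\to k$ be the sum of the $c_j$. Then on $G_r$, each $f_j$ factors through $c$, and $c\ot M=0$.

By Proposition \ref{prop:free}, $\Psi C$ is free, so $\Psi c$ has components $\gamma_i:\psi^{m_i}[-m_i]\to\one$, for $1\leq i\leq t$, say. By Corollary \ref{cor:kill}, $\gamma_i\ot Z=0$. The classes $\theta_i=\gamma_i^{\ot2}\in\sH(\cE)$ therefore annihilate $Z$, and it remains to show that $K=K(\theta_1,\dots,\theta_t)$ lies in $\la Z\ra$.

Put $a=3t+1$, and form the following triangles in $\Db(G)$:
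\[
C^{\ot a}\xrightarrow{c^{\ot a}}k\xrightarrow{\eta}C'\to,\qquad M^*\ot M\xrightarrow{\rm ev}k\xrightarrow{\xi}J\to.
\]
Since $\xi\ot M=0$, it follows from \eqref{eq:fp} and (B3) that on $G_r$ we have $\xi^{\ot m}\ot K(f_1^a,\dots,f_s^a)=0$ for some $m$. Also on $G_r$, $\eta\circ f_j^a=0$, so that $\eta$ factors through each $\cone(f_j^a)$, and $\eta^{\ot s}$ factors through $K(f_1^a,\dots,f_s^a)$. Thus $\eta^{\ot s}\ot\xi^{\ot m}$ vanishes on $G_r$, and by Corollary \ref{cor:kill},
\be\label{eq:van}
(\Psi\eta)^{\ot s}\ot(\Psi\xi)^{\ot m}=0.
\ee
Each component of $(\Psi c)^{\ot a}$ contains some $\gamma_i$ at least four times as a tensor factor. So $(\Psi c)^{\ot a}\ot K=0$ by (B3), and $\Psi\eta\ot K$ is a split monomorphism. The same is then true of $(\Psi\eta)^{\ot s}\ot K$, and \eqref{eq:van} gives $(\Psi\xi)^{\ot m}\ot K=0$. Therefore $K$ is a summand of $\cone((\Psi\xi)^{\ot m})[-1]\ot K$. This object lies in $\la Z\ra$, because $\cone(\Psi\xi)=Z^*\ot Z[1]$. \qed

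\section{Commutative algebras and the norm.}\label{s:norm}

In this section we remove the hypotheses of \S\ref{s:sc}, for those objects which carry a commutative algebra structure.

\subsection{Galois coverings}
Call a commutative algebra in $\cV$ {\it local} if it has a nilpotent ideal with quotient $\one$.

\begin{lemma}\label{lem:loc}
\begin{enumerate}
\item A commutative algebra in $\cV$ is a finite product of local algebras.
\item If $\cE$ is simply connected and $\omega:\cE\to\cV$ is a tensor functor, then any commutative algebra $A\in\cE$ is a finite product of algebras $A_i$ with $\omega A_i$ local.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite{CST}, the quotient of an algebra in a finite tensor category by its largest nilpotent ideal is a finite product of simple algebras, and simple algebras are exact. If $B\in\cV$ is simple and commutative, its modules therefore form a tensor category. The functor $B\ot-$ is fully faithful by Theorem \ref{thm:beo}(1), so $\Hom(X,B)=\Hom(X,\one)$ for all $X$, and $B=\one$. The Chinese remainder theorem now gives (1).

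For (2), write $\omega A=\prod_{i=1}^mB_i$ with $B_i$ local, and let $I$ be the kernel of the multiplication $A\ot A\to A$. For large $j$, $\omega$ takes $(A\ot A)/I^j$ to $\prod_iB_i\ot B_i$. The equaliser $A'$ of the two maps $A\to(A\ot A)/I^j$ is thus a subalgebra with $\omega A'=\prod_{i=1}^m\one$. Its trace form is non-degenerate, so $A'$ is separable, and hence is a product of $m$ copies of $\one$. Its idempotents give the required decomposition.
\end{proof}

\begin{lemma}\label{lem:gal}
A finite tensor category $\cF$ is the category $\cE^\Pi$ of equivariant objects for an action of a finite group $\Pi$ on a simply connected category $\cE$. Any tensor functor $\omega:\cF\to\cV$ factors through $\cE$.
\end{lemma}
\begin{proof}
If $B\in\cF$ is an indecomposable separable commutative algebra, its modules form a finite tensor category $\cE$ of Frobenius-Perron dimension ${\rm FPdim}(\cF)/{\rm FPdim}(B)$ (cf. \cite[\S6.2]{EGNO}). The length of $B$ is thus bounded, and we choose $B$ of maximal length. A separable algebra in $\cE$ is separable in $\cF$, so $\cE$ is simply connected. In particular the $B$-algebra $B\ot B$ is a product of copies of $B$. This means that $B$ is Galois, with group $\Pi={\rm Aut}(B)$, and $\cF\simeq\cE^\Pi$ by descent. By Lemma \ref{lem:loc}(1) the separable algebra $\omega B$ is a product of copies of $\one$, and $X\mapsto\omega X\ot_{\omega B}\one$ is the required functor on $\cE$.
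\end{proof}

\subsection{The norm}
We shall use the construction of Evens \cite[Chs. 5, 6]{Ev}, which carries over to equivariant objects. For subgroups $\pi'\leq\pi\leq\Pi$ and a bounded complex $X$ over $\cE^{\pi'}$, the symmetry makes
\[
\sN_{\pi'}^\pi X=\bigotimes_{g\in\pi/\pi'}gX
\]
a complex over $\cE^\pi$. The (non-additive) functor $\sN_{\pi'}^\pi$ is monoidal and preserves quasi-isomorphisms, so it passes to derived categories.

Let $A\in\cE^\Pi$ be a commutative algebra. An element of $\bigoplus_i\Ext_{\cE^{\pi'}}^{2i}(\one,A)$, not necessarily homogeneous, is a morphism from $\one$ to a finite sum of objects $A[2i]$. Applying $\sN_{\pi'}^\pi$ and then the multiplication of $A$, we obtain the norm map
\[
\sn_{\pi'}^\pi:\bigoplus_i\Ext_{\cE^{\pi'}}^{2i}(\one,A)\longrightarrow\bigoplus_i\Ext_{\cE^\pi}^{2i}(\one,A).
\]
It is natural in $A$ and takes $1$ to $1$, and grouping the tensor factors by double cosets gives the Mackey formula. We need the latter only in the following case. If a class $\phi\in\sH(\cE^\pi)$ restricts to zero on all proper subgroups of $\pi$, then
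\be\label{eq:mack}
{\rm res}^\Pi_\pi\,\sn_\pi^\Pi(1+\phi)=\prod_{g\in N_\Pi(\pi)/\pi}(1+g\phi).
\ee
The use made of this formula below is modelled on the proof of Quillen's stratification theorem in \cite[Ch. 9]{Ev}.

\begin{theorem}\label{thm:alg}
Any commutative algebra $A$ in a finite tensor category $\cF$ is of Koszul type.
\end{theorem}
\begin{proof}
We may assume that $A\neq0$. Choose $\omega:\cF\to\cV$ by Theorem \ref{thm:beo}(2). If $p$ is odd we may replace $\cF$ by $\cF\bt\sVec$, since this leaves $\sH(\cF)$ unchanged, and each ideal $\mathcal I$ of $\Db(\cF)$ gives an ideal $\mathcal I\oplus(\mathcal I\ot\psi)$ of the larger category. By Lemma \ref{lem:gal} we then have $\cF=\cE^\Pi$, where $\cE$ satisfies the hypotheses of \S\ref{s:sc}.

Let $\fP$ be a prime containing $A$. We shall construct the class required by Lemma \ref{lem:crit} in four steps.

\noindent{\bf Step 1.} Choose a minimal subgroup $\pi\leq\Pi$ such that $\fP$ is the preimage of a prime $\fP'$ of $\Db(\cE^\pi)$. By (B4), $\fP'$ contains the permutation module $k[\pi/\pi']$ for each proper subgroup $\pi'$. An object $X$ induced from $\pi'$ is a summand of $k[\pi/\pi']\ot X$, so $\fP'$ contains all objects induced from proper subgroups. As $\one\notin\fP'$, it follows that $\pi$ is a $p$-group.

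Each maximal subgroup $\pi'$ of $\pi$ is normal of index $p$, and defines the extension
\[
0\to k\to k[\pi/\pi']\to k[\pi/\pi']\to k\to0,
\]
whose class vanishes on $\pi'$ and has its cone in $\fP'$. Let $\epsilon\in\sH(\cE^\pi)$ be the product of these classes. Then $\epsilon\notin\rho(\fP')$, and $\epsilon$ restricts to zero on all proper subgroups.

\noindent{\bf Step 2.} Write $\sN=\sN_1^\pi$ and $\sn=\sn_1^\pi$, and put
\[
\fQ=\{X\in\Db(\cE)\mid\sN X\in\fP'\}.
\]
If $0\to X'\to X\to X''\to0$ is an exact sequence of complexes, then $\sN X$ has a filtration with bottom layer $\sN X'$ and top layer $\sN X''$. The other layers are sums indexed by non-empty proper subsets of $\pi$. Such a subset has a proper stabiliser, so these layers lie in $\fP'$. Thus $\fQ$ is closed under extensions. Since $\sN$ is monoidal and preserves retracts, $\fQ$ is a prime ideal. Representing a class $\theta\in\sH(\cE)$ by an inclusion $X'\to X$, we see from the same filtration that
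\be\label{eq:nrho}
\theta\notin\rho(\fQ)\implies\sn\theta\notin\rho(\fP').
\ee

\noindent{\bf Step 3.} In $\cE$, write $A=\prod A_i$ as in Lemma \ref{lem:loc}(2). The $A_i$ are the indecomposable factors of $A$, so they are permuted by $\pi$, and in $\cE^\pi$ the algebra $A$ is a product over the orbits. The factor belonging to an orbit with more than one element is induced from a proper subgroup, and is annihilated by $\epsilon$.

Suppose that $A_i$ is fixed by $\pi$. Multiplication is then a surjection $\sN A_i\to A_i$ of algebras in $\cE^\pi$, whose kernel is nilpotent because $\omega A_i$ is local. Hence $\sN A_i$ has a finite filtration whose quotients are $A_i$-modules. An $A_i$-module $X$ is a summand of the object $A_i\ot X$, so $\sN A_i\in\la A_i\ra\subseteq\fP'$, i.e. $A_i\in\fQ$. By Theorem \ref{thm:sc} and Lemma \ref{lem:crit}, some class $\theta_i\notin\rho(\fQ)$ annihilates $A_i$ in $\cE$. Then $\sn\theta_i$ annihilates $\sN A_i$, and therefore also its module $A_i$.

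Let $\phi=\epsilon\prod\sn\theta_i$, the product being over the fixed factors. This class annihilates $A$ in $\cE^\pi$, restricts to zero on all proper subgroups, and by \eqref{eq:nrho} lies outside $\rho(\fP')$. Its degree is positive, since $A\neq0$.

\noindent{\bf Step 4.} The image of the right side of \eqref{eq:mack} in the graded domain $\sH(\cE^\pi)/\rho(\fP')$ has a non-zero component of positive degree, because that of its factor $1+\phi$ does. So some homogeneous component $\theta$ of $\sn_\pi^\Pi(1+\phi)$, of positive degree, lies outside $\rho(\fP)$. On the other hand, $1+\phi$ has image $1$ in $\Ext^*_{\cE^\pi}(\one,A)$. By naturality, its norm has image $1$ in $\Ext^*_\cF(\one,A)$, and $\theta$ has image $0$. Since $\theta\ot A$ is multiplication by this image, $\theta$ annihilates $A$.
\end{proof}

\section{The diagonal and the classification of ideals.}\label{s:diag}

Let $\cC$ be any finite tensor category, and write $\sH=\sH(\cC)$ and $\cT=\cT(\cC)$. We now follow the familiar principle that a description of the diagonal yields a description of all objects. Our description is not a resolution, but a relation of mutual generation, in the spirit of the proxy-small objects of \cite{DGI}.

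\subsection{The diagonal algebra}
The tensor product defines a tensor functor $\delta:\cC\bt\cC\to\cC$. It preserves projective objects, so its right adjoint $\delta_*$ is exact. The object $\Delta=\delta_*\one$ is a commutative algebra in $\cC\bt\cC$, and $\Delta\ot Y\cong\delta_*\delta Y$ naturally in $Y$. A class $\theta$ annihilates $\Delta$ if and only if $\delta\theta=0$. For $x\in\sH$ write $\partial x=x\bt1-1\bt x$.

\begin{proposition}\label{prop:diag}
There are classes $x_1,\dots,x_s\in\sH$ of positive degree such that $\la\Delta\ra=\la K(\partial x_1,\dots,\partial x_s)\ra$. This remains true when further classes of positive degree are added to the list.
\end{proposition}
\begin{proof}
By Theorem \ref{thm:alg} there are classes $\theta_j$ with $\delta\theta_j=0$, whose Koszul object lies in $\la\Delta\ra$. By the K\"unneth formula and graded commutativity, $\theta_j^p\in\sH\ot\sH$. The kernel of the multiplication $\sH\ot\sH\to\sH$ is generated by the elements $\partial x$, so we may choose the $x_i$ in such a way that all $\theta_j^p$ lie in the ideal generated by the $\partial x_i$.

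If a prime $\fP$ contains $\Delta$, then some $\theta_j$, and hence some $\partial x_i$, lies outside $\rho(\fP)$. So $\fP$ contains $K=K(\partial x_1,\dots,\partial x_s)$, and $K\in\la\Delta\ra$ by (B1). Conversely, the $\partial x_i$ annihilate $\Delta$, so that $\Delta$ is a summand of $\Delta\ot K$, up to a shift.
\end{proof}

\begin{corollary}\label{cor:fg}
For each $X\in\Db(\cC)$, the module $\Hom^*(\one,X)$ is finite over the subalgebra of $\sH$ generated by the $x_i$. In particular $\sH$ is finitely generated.
\end{corollary}
\begin{proof}
Let $P\in\cC$ be a non-zero projective object. Since the $x_i$ annihilate $P$, we have
\[
K(x_1,\dots,x_s)\bt P\cong K(\partial x_1,\dots,\partial x_s)\ot(\one\bt P)\in\la\delta_*P\ra.
\]
Now $\delta_*P$ is injective, hence projective, so $\la\delta_*P\ra$ consists of perfect complexes. By the K\"unneth formula, $\Hom^*(K(x_1,\dots,x_s),X)$ is therefore finite dimensional. Put $W_i=\Hom^*(K(x_1,\dots,x_i),X)$. These graded modules are bounded below, and $W_{i-1}/x_iW_{i-1}$ embeds in a shift of $W_i$. By Nakayama's lemma and descending induction on $i$, they are all finite.
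\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Corollary \ref{cor:fg}, supports are defined, the support of a compact object is the zero set of its annihilator, and we may suppose that the $x_i$ generate $\sH$. Let $R=k[t_1,\dots,t_s]$, with $\deg t_i=\deg x_i$, be regarded as a dg algebra with zero differential. The surjection $t_i\mapsto x_i$ identifies $\Spec\sH$ with a subset of $\Spec R$.

Since $k[t_i]$ is a free associative algebra, $x_i$ makes $\one$ a $k[t_i]$-module in $\cT$. The tensor product of these $s$ modules is an $R$-module $\one_R$ whose underlying object is $\one$. We obtain a functor which preserves colimits,
\[
\lambda:\mathrm D(R)\longrightarrow\cT,\qquad\lambda(W)=\one_R\ot_RW.
\]

\begin{lemma}\label{lem:lam}
For each $X\in\cT$ there is an object $W\in\mathrm D(R)$ such that $X$ and $\lambda(W)$ generate the same localising ideal.
\end{lemma}
\begin{proof}
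Let $q:\cT(\cC\bt\cC)\to\cT$ be right adjoint to $A\mapsto A\bt\one$, and for $Y\in\cT(\cC\bt\cC)$ put $Y\star X=q(Y\ot(\one\bt X))$. This is $k$-linear and exact in $Y$. Since $q\delta_*\cong\id$, we have, for $A,B\in\Db(\cC)$,
\be\label{eq:s1}
(\Delta\ot(A\bt B))\star X\cong A\ot B\ot X.
\ee
Further, the natural map $A\ot_k\RHom(\one,B\ot X)\to(A\bt B)\star X$ is an equivalence. For compact $X$ this is the K\"unneth formula, and both sides preserve colimits in $X$.

The Koszul resolution of $R$ over $R\ot R$ identifies $(\one_R\bt\one_R)\ot_{R\ot R}R$ with $K=K(\partial x_1,\dots,\partial x_s)$. It follows that
\be\label{eq:s2}
(K\ot(A\bt B))\star X\cong A\ot\lambda(W),\quad\text{where }W=\RHom(\one,\one_R\ot B\ot X).
\ee
Now take both $A$ and $B$ to be the sum of the simple objects of $\cC$. Then $A\bt B$ generates $\Db(\cC\bt\cC)$ as a thick subcategory. So by Proposition \ref{prop:diag}, $\Delta\ot(A\bt B)$ and $K\ot(A\bt B)$ generate the same thick subcategory. The same is therefore true of the right sides of \eqref{eq:s1} and \eqref{eq:s2}. As $\one$ is a summand of $A$ and of $B$, the lemma follows.
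\end{proof}

For $\fp\in\Spec R$, let $k(\fp)$ be the graded residue field, and put $\kappa_\fp=\lambda(k(\fp))$.

\begin{lemma}\label{lem:kap}
If $\fp\in\Spec\sH$ then $\kappa_\fp\in\cT_\fp$. Otherwise $\kappa_\fp=0$.
\end{lemma}
\begin{proof}
For compact $C$ we have $\RHom(C,\kappa_\fp)\cong\RHom(C,\one_R)\ot_Rk(\fp)$. This gives a spectral sequence with finitely many columns, natural in $C$,
\[
\Tor^R(\Hom^*(C,\one),k(\fp))\Longrightarrow\Hom^*(C,\kappa_\fp).
\]
Let a homogeneous element $f\in R$ act on $C$ through its image in $\sH$. On the left side it acts as its residue in $k(\fp)$. On the right side it therefore acts nilpotently if $f\in\fp$, and invertibly if $f\notin\fp$. This proves the first assertion. If $\fp\notin\Spec\sH$, some $f\notin\fp$ has image zero in $\sH$, and the second follows.
\end{proof}

By \cite[Thm. 5.2]{BIK2}, which is the dg version of a theorem of Neeman, each localising subcategory of $\mathrm D(R)$ is generated by the objects $k(\fp)$ which it contains. Combining this with the two lemmas, we find that {\it every localising ideal of $\cT$ is generated by a set of objects $\kappa_\fp$ with $\fp\in\Spec\sH$}.

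For $\fp\in\Spec\sH$ the ideal $\cT_\fp$ is non-zero, because $\supp(\one)=\Spec\sH$, and it contains no non-zero $\kappa_{\fp'}$ with $\fp'\neq\fp$. Hence $\kappa_\fp\neq0$, and $\cT_\fp$ is generated by any one of its non-zero objects. For any subset $\Sigma\subseteq\Spec\sH$, the localising ideal generated by the $\kappa_\fp$ with $\fp\in\Sigma$ therefore has support $\Sigma$. This proves (1).

The inclusion of the left side of \eqref{eq:tpp} in the right is clear. If $\fp\in\supp(X)$, then $\Gamma_\fp\ot X$ generates $\cT_\fp$, which contains $\Gamma_\fp$. So $\Gamma_\fp\ot X\ot Y=0$ implies that $\Gamma_\fp\ot Y=0$, and (2) follows.

An ideal of $\Db(\cC)$ consists of the compact objects in the localising ideal which it generates, so by (1) it is determined by its support. Compact objects have closed supports, and every closed set occurs, since the support of a Koszul object is the zero set of its classes. This gives the bijection in (3). By \cite[Thm. 5.2]{B1}, the map $\fp\mapsto\{X\mid\fp\notin\supp(X)\}$ is then a homeomorphism onto the Balmer spectrum, and its inverse is evidently $\rho$. Finally, the stable category is the quotient of $\Db(\cC)$ by the ideal of perfect complexes, whose support consists of the maximal homogeneous ideal of $\sH$ alone. Its spectrum is the complement of this point, which is $\Proj\sH$. This completes the proof of Theorem \ref{thm:main}. \qed

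\subsection{Some examples}
Theorem \ref{thm:beo}(2) was used only to provide a tensor functor from $\cC\bt\cC$ to some $\Ver_{p^n}$, and for this it is enough to have one from $\cC$. In the first three examples such a functor is given in advance, so that they are independent of that result.

\begin{enumerate}
\item Let $p$ be odd, and let $\cC$ be the category of finite dimensional modules for a finite supergroup scheme, for instance the restricted modules for a restricted Lie superalgebra. Theorem \ref{thm:main} gives the classification of ideals and the formula \eqref{eq:tpp}, with no assumption of unipotence.
\item The category $\Ver_{p^{n+1}}$ is stratified by its cohomology, as was hoped in \cite[\S1]{BE}. The cohomology ring is shown in \cite{BE} to have Krull dimension $n$. So for $n\geq1$, the Balmer spectrum of the stable category is the underlying space of a projective scheme of dimension $n-1$.
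\item For a simple algebraic group $G$ and $p$ sufficiently large, Newton \cite[Thm. 1]{N} constructs finite tensor categories $\Ver_{p^n}(G)$ with tensor functors to $\Ver_{p^n}$. These too are stratified by their cohomology.
\item Let $X$ and $Y$ be finite dimensional modules for a finite dimensional triangular Hopf algebra over $k$. Then $X\ot Y$ is projective if and only if the supports of $X$ and $Y$ in $\Proj\sH$ are disjoint.
\end{enumerate}

\begin{remark}
The conjecture of \cite{NVY} is made for all finite tensor categories. Our argument uses the symmetry for the functor $\omega$, for the exterior powers and for the norm, and we make no claim about categories which are merely braided.
\end{remark}

\end{document}
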